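# The elliptic Weyl character formula over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ganter showed that, in equivariant elliptic cohomology with complex coefficients, the transfer along $G/H\to\mathrm{pt}$ is given by the Weyl–Kac formula. We prove an integral version, with no primes inverted. For simply connected $G$ we show that the transfer is split surjective. This determines the $RO(G)$-graded coefficients and gives $\mathrm{TMF}^G\simeq\mathrm{TMF}$ and $K(2)^*(BG)\cong K(2)^*(BT)^W$ for all such $G$. We also replace Ganter's epimorphism $(G/H)_{A_T}\to A_T\times_{A_G}A_H$ by an isomorphism valid in all Lie types.

## 1. Results

### Notation

Let $R$ be an even, weakly periodic $E_\infty$-ring with $\pi_0R$ noetherian, equipped with an oriented elliptic curve. Let $E\to S=\operatorname{Spec}\pi_0R$ be the underlying curve. Examples are complex elliptic curves and the affine étale charts of the moduli stack $\mathcal M_{ell}$. The limit over these charts is $\mathrm{TMF}$.

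Let $G$ be a compact connected Lie group of rank $r$, with maximal torus $T$ and Weyl group $W$. For nonzero $\lambda\in\widehat T$ put
$$Y=\operatorname{Hom}(\widehat T,E),\qquad \rho:Y\to Y/W,\qquad D_\lambda=\ker(\lambda:Y\to E),\qquad D=\sum_{\alpha>0}D_\alpha .$$
The last sum is over the positive roots. The $D_\lambda$ are relative Cartier divisors, so identities between sections of line bundles can be checked away from finitely many of them.

Let $R_G$ be the genuine $G$-spectrum of integral equivariant elliptic cohomology, recalled in §3. For a closed subgroup $H\supseteq T$ and a virtual real representation $V$ of $H$, write $R[V]^H=(S^V\wedge R_H)^H$. We always normalize so that $\dim V^T=0$, which only shifts degrees.

Write $V|_T=\sum m_\lambda\mathbb C_\lambda$, summing over nonzero $\lambda$ up to sign, and put
$$\mathbb L_V=\mathcal O_Y\Big(\sum m_\lambda D_\lambda\Big).$$
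The group $W_H=N_H(T)/T$ acts on $\mathbb L_V$ by its action on functions, twisted by the sign $\epsilon_V=\det V^T$. There are a character map and, when $V$ comes from $G$, a transfer:
$$\chi:\pi_0R[V]^H\to H^0(Y,\mathbb L_V)^{W_H},\qquad \pi_!:R[V+\mathfrak g/\mathfrak h]^H\to R[V]^G .$$
By Lemma 7 they satisfy
$$\chi(\pi_!x)=\sum_{w\in W/W_H}w\,\chi(x).\tag{1}$$
Over $\mathbb C$ and for $H=T$, writing sections as theta functions divided by Euler classes turns (1) into the Weyl–Kac formula.

### Previous results

Ganter [Ga] works over $\mathbb C$, where the $G$-equivariant theory is *defined* by taking $W$-invariants. She identifies the coefficients with Looijenga's theta functions and the transfer with the Weyl–Kac formula. For torsion-free $\pi_1G$ she constructs an epimorphism
$$\varphi:\operatorname{Spec}\mathcal Ell_T(G/H)\to Y\times_{Y/W}Y/W_H .$$
She shows that it is an isomorphism if centralizers of commuting pairs are connected. Ganter and Ram [GR] use a Borel model built from complex theta functions.

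Integrally, the $G$-theory is defined by extension from all abelian subgroups, and its relation to $W$-invariants has to be proved. Lurie [Lu] sketched the theory and its connection with loop groups. Gepner and Meier [GM] constructed it and computed $\mathrm{TMF}^T$.

An announced sequel to [GM] is quoted in [LY, To]. It asserts that $\mathrm{TMF}^G$ is dualizable, and that the theory is represented by spectral schemes when $\pi_1G$ is torsion-free. We do not use it. The only integral calculations for simply connected groups that I know concern $SU(n)$ and $Sp(n)$; see [LY]. The Morava $K$-theory of $BG$ has been computed for particular groups, for example in [KY].

### New results

**Theorem 1.** *Let $G$ be semisimple.*

*(a) The image of $\chi\circ\pi_!:\pi_0R[\mathfrak g/\mathfrak t]^T\to H^0(Y,\mathcal O)=\pi_0R$ is the ideal generated by $|\pi_1G|$.*

*(b) If $G$ is simply connected, then $1\in\pi_0R^G$ is a transfer from $T$. For every closed $H\supseteq T$ and every $G$-spectrum $X$, the transfer $R_H^{*+\mathfrak g/\mathfrak h}(X)\to R_G^*(X)$ is naturally split surjective, and restriction $R_G^*(X)\to R_H^*(X)$ is naturally split injective.*

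By (a), simple connectivity is necessary for (b) to hold for all $R$.

For simply connected $G$ and a finite $G$-spectrum $X$, the theory gives sheaves $\mathcal Ell_G^n(X)$ on $Y/W$; see §4.

**Theorem 2.** *Let $G$ be simply connected.*

*(a) For every $V$ we have $\mathcal Ell_G^{\rm odd}(S^{-V})=0$, and $\chi$ identifies $\mathcal Ell_G^0(S^{-V})$ with $(\rho_*\mathbb L_V)^W$.*

*(b) The unit $R\to R^G$ is an equivalence. Hence $\mathrm{TMF}^G\simeq\mathrm{TMF}$.*

*(c) Let $G$ be simple, with dual Coxeter number $h$ and basic invariant form $I$. Define the level $k$ of $V$ by $\sum m_\lambda\lambda(x)^2=kI(x,x)$. Let $N_k$ be the number of irreducible positive energy representations of $LG$ of level $k$.*

- *If $k\ge0$, then $R[V]^G$ is a projective $R$-module of rank $N_k$, and $\chi:\pi_0R[V]^G\to H^0(Y,\mathbb L_V)^W$ is bijective. Every invariant section is a Weyl–Kac sum (1).*
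- *If $-h<k<0$, then $R[V]^G=0$ and $\mathrm{TMF}[V]^G=0$.*
- *If $k\le-h$, then $\Sigma^rR[V]^G$ is a projective $R$-module of rank $N_{-k-h}$.*

**Theorem 3.** *Suppose $\pi_1G$ is torsion-free. Let $p$ be any prime and let $\mathbf E$ be height two Morava $E$-theory over $\overline{\mathbb F}_p$. Then restriction gives isomorphisms*
$$\mathbf E^*(BG)\cong\mathbf E^*(BT)^W,\qquad K(2)^*(BG)\cong K(2)^*(BT)^W .$$
*In particular, these groups are concentrated in even degrees.*

This includes $\mathrm{Spin}(n)$ and $E_8$ at $p=2$.

For the last theorem, let $G$ be simple and simply connected. Let $\Theta$ be the Looijenga line bundle, and put
$$\widetilde Y=\operatorname{Spec}_Y\bigoplus_{j\in\mathbb Z}\Theta^j,\qquad \mathcal P_H=[(\widetilde Y/W_H)/\mathbb G_m].$$
The stack $\mathcal P_G$ is a family of weighted projective stacks with coarse space $Y/W$; see §5.

**Theorem 4.** *Let $G$ be simple and simply connected. Let $S$ be regular, connected and flat over $\mathbb Z$, for example $\operatorname{Spec}\mathbb C$ or a connected étale chart of $\mathcal M_{ell}$.*

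*(a) Let $H\supseteq T$ be connected with $\pi_1H$ torsion-free; every Levi subgroup qualifies. Then $\mathcal Ell_T^{\rm odd}(G/H)=0$ and*
$$\operatorname{Spec}\mathcal Ell_T^0(G/H)\cong Y\times_{\mathcal P_G}\mathcal P_H .$$

*(b) For $H=T$, the map $\varphi$ is an isomorphism if and only if $G$ is isomorphic to some $SU(n)$ or $Sp(n)$.*

*(c) For every finite $G$-spectrum $X$, the sheaf $\mathcal Ell_T^n(X)$ descends naturally to a coherent sheaf on $\mathcal P_G$. The direct image of this sheaf on $Y/W$ is $\mathcal Ell_G^n(X)$.*

**Credit for the methods.** Splitting off the $G$-theory by a transfer is Atiyah's argument in $K$-theory [At]. Formula (1) is fixed point localization, as in [BE, Ga]. The algebraic input is Proposition 5. Its simply connected case amounts to a nonvanishing statement that Rains proves type by type [Ra, proof of Theorem 3.9]. We give a uniform proof, which also finds the exact ideal for every semisimple group. Theorem 4 uses a theorem of Davis [Da], stated in §5.

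## 2. The image of the Weyl–Kac sum

In this section $E$ is an elliptic curve over any affine scheme $S$. Put $J=\sum_{w\in W}w$.

**Proposition 5.** *Let $G$ be semisimple and $e=|\pi_1G|$. Then $J$ maps $H^0(Y,\mathcal O(D))$ onto the ideal $e\,\mathcal O(S)$ of constant functions.*

We use two standard facts about an ample line bundle $L$ on an abelian scheme [Mu, §§16, 23; MB, Ch. V].

- Its higher cohomology vanishes, and $H^0(L)$ is locally free and commutes with base change. If $H^0(L)$ has rank $d$, then the kernel $K(L)$ of the polarization has order $d^2$.
- Over an algebraically closed field of any characteristic, $H^0(L)$ is an irreducible representation of the theta group scheme. This is the extension of $K(L)$ by $\mathbb G_m$ consisting of the lifts of translations to $L$.

*Proof.* Put $L=\mathcal O(D)$ and $M=H^0(Y,L)$. Write $Y=E\otimes X_*$, where $X_*$ is the cocharacter lattice. The polarization of $L$ is induced by
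$$b:X_*\to\widehat T,\qquad b(x)=\sum_{\alpha>0}\alpha(x)\alpha .$$
This form is positive definite, so $L$ is ample and $M$ has rank $d=|\det b|$. The section $1\in M$ is nonzero on every fibre, so it is locally part of a basis.

The assertion is local on $S$ and stable under base change. We may therefore assume that $E$ is the Weierstrass curve over
$$S=\operatorname{Spec}\mathbb Z[a_1,a_2,a_3,a_4,a_6,\Delta^{-1}].$$

**Step 1. For any elliptic curve over a domain $A$ of characteristic zero, $M^W=A\cdot1$.**

Over the fraction field, $D$ is reduced. The reflection $s_\alpha$ fixes $D_\alpha$ pointwise and acts by $-1$ on its normal bundle. So an invariant function cannot have a simple pole along a component of $D_\alpha$, and invariant sections are constant. The claim follows because $M/A\cdot1$ is torsion-free.

Thus $\mathfrak a=J(M)$ is an ideal of $\mathcal O(S)$. It contains $J(1)=|W|$.

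**Step 2. A duality.** Let $A$ be the strict henselization of $S$ at a point of characteristic $p>0$, and work over $A$. We construct an elliptic curve $E'/A$ and a $W$-equivariant isomorphism $M^\vee\cong M'$. Here $Y',L',M'$ are the objects attached to $E'$. The construction is a variant of Zarhin's trick.

Choose an integer $m>0$ divisible by $2pd$. Then $K=K(L)$ lies in $Y[m]$. The integer $n=m^2-1$ is odd and invertible in $A$. Choose a cyclic subgroup $C\subset E$ of order $n$, and let $\psi:E\to E'=E/C$ be the quotient. Since $\psi$ is an isomorphism on $m$-torsion, it identifies $K$ with $K(L')$.

The points of $C$ sum to zero. Abel's theorem and the theorem of the cube give
$$\mathcal O_E(0)\otimes\psi^*\mathcal O_{E'}(0)\cong\mathcal O_E(0)^{\otimes m^2}\cong[m]^*\mathcal O_E(0).$$
Put $N=L\boxtimes L'$ and $\gamma=(1,\psi):Y\to Y\times Y'$. Pulling back along the positive roots and tensoring gives
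$$\gamma^*N\cong[m]^*L .$$

Consider the extension of $K$ by $\mathbb G_m$ formed by the lifts to $N$ of translations by $\gamma(K)$. Restriction along $\gamma$ identifies it with the group of lifts to $[m]^*L$ of translations by $K$. The latter extension has a canonical splitting, because $[m]$ is $K$-invariant.

This splitting is $W$-equivariant. Indeed, the $W$-linearizations of $\gamma^*N$ and $[m]^*L$ differ by scalars, so they induce the same conjugation action on lifts. Hence $K\rtimes W$ acts on $N$.

It follows that $N$ descends to an ample line bundle on $(Y\times Y')/\gamma(K)$, with Euler characteristic $d^2/d^2=1$. So $(M\otimes M')^K$ is free on one generator $\vartheta$, and $\vartheta$ is nonzero on the closed fibre. The group $W$ acts on $\vartheta$ through a character $\kappa:W\to\{\pm1\}$.

View $\vartheta$ as a map $M^\vee\to M'$. Since $\vartheta$ is $K$-invariant and $\psi(K)=K(L')$, its image on the geometric closed fibre is stable under the theta group scheme of $L'$. That image is nonzero. By irreducibility and Nakayama's lemma, $\vartheta$ is an isomorphism.

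It remains to show that $\kappa=1$. We compute the trace of $s_\alpha$ on $M$ on the geometric generic fibre, by the holomorphic Lefschetz formula. The fixed locus is $\ker(\alpha^\vee\circ\alpha)$. It is a smooth divisor with trivial tangent and normal bundles. Let $\delta>0$ be the Euler characteristic of $L|_{D_\alpha}$. There are two cases.

- If $\alpha^\vee$ is primitive in $X_*$, the fixed locus is $D_\alpha$. There $s_\alpha$ acts on $L$ by $-1$, so the trace is $-\delta/2$.
- Otherwise $\alpha^\vee$ is twice a primitive vector. The fixed locus is $D_\alpha$ together with three translates, on which $s_\alpha$ acts on $L$ by $+1$. The trace is $(3-1)\delta/2$.

The traces of $s_\alpha$ on $M^\vee$ and $M'$ are therefore nonzero and have the same sign. So $\kappa(s_\alpha)=1$ for every root $\alpha$.

**Step 3. The ideal $\mathfrak a$ is invertible.**

At points of characteristic zero, $\mathfrak a$ is the unit ideal. Over $A$ as in Step 2, Steps 1 and 2 give $(M^\vee)^W=A\ell$, where $\ell$ corresponds to $1\in M'$. Since $1$ is part of a basis of $M'$, the functional $\ell:M\to A$ is surjective. Now $J\in(M^\vee)^W$, so $J=c\ell$ for some $c\in A$. Thus $\mathfrak aA=(c)$, and $c\neq0$.

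Since $S$ is regular, it now suffices to compare $\mathfrak a$ with $(e)$ at points of codimension one. At such points of characteristic zero, both are the unit ideal. The only remaining points are the generic points of the irreducible fibres $S\otimes\mathbb F_p$.

**Step 4. The simply connected case.**

It suffices to find one point of $S\otimes\mathbb F_p$ at which $J\ne0$. Take the Tate curve over $\mathbb F_p((q))$. Here $X_*$ is the coroot lattice, and $Y^{an}=(\mathbb G_m^{an}\otimes X_*)/q^{X_*}$. Put
$$\theta(u)=\prod_{i\ge0}(1-q^iu)\prod_{i\ge1}(1-q^iu^{-1}),\qquad \Pi(z)=\prod_{\alpha>0}\theta(z^\alpha).$$
From $\theta(q^ju)=(-u)^{-j}q^{-j(j-1)/2}\theta(u)$ we get
$$f(z):=\sum_{x\in X_*}\frac1{\Pi(q^xz)}=\frac1{\Pi(z)}\sum_{x\in X_*}\ \prod_{\alpha>0}(-z^\alpha)^{\alpha(x)}\,q^{\alpha(x)(\alpha(x)-1)/2}.$$
The last series converges everywhere, and $f$ is periodic. By rigid GAGA, $f\in M$.

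The exponent of $q$ in the term indexed by $x$ is nonnegative. It vanishes only if $\alpha(x)\in\{0,1\}$ for all $\alpha>0$. This forces $x=0$, since the coroot lattice contains no nonzero minuscule coweight.

Choose $z$, over a finite extension, with unit coordinates and with reduction satisfying $\bar z^\alpha\neq1$ for all roots. Then $Jf(z)$ reduces to
$$\sum_{w\in W}\ \prod_{\alpha>0}(1-\bar z^{w\alpha})^{-1}=1,$$
by the Weyl denominator formula. So $J\neq0$.

**Step 5. The general case.**

Let $A$ be the strict henselization of $S$ at the generic point of $S\otimes\mathbb F_p$. The closed fibre of $E_A$ is ordinary. Let $Y_{sc}\to Y$ be the isogeny induced by the universal cover of $G$. Its kernel $Z$ is a product of groups $E[n_i]$ with $\prod n_i=e$. Hence the identity component $Z^0$ is of multiplicative type, and $Z/Z^0$ is constant, of order $e$ times a unit of $A$.

The roots vanish on $Z$, so $W$ fixes $Z$ pointwise. The functional $J:M_{sc}\to A$ is therefore invariant under translation by $Z$. It is surjective by the simply connected case. Since $Z^0$ is linearly reductive, $J$ is still surjective on $M_1=M_{sc}^{Z^0}$.

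Let $\nu:Y_{sc}/Z^0\to Y$ be the remaining étale isogeny, so that $M_1=H^0(Y,\nu_*\mathcal O\otimes L)$. On the geometric closed fibre, the kernel of the trace $\nu_*\mathcal O\to\mathcal O$ is the bundle associated with a representation of the abelian group $Z/Z^0$. It is thus an iterated extension of torsion line bundles, and its twist by $L$ has no $H^1$. So $\operatorname{Tr}:M_1\to M$ is surjective.

Finally, $J\circ\operatorname{Tr}=|Z/Z^0|\cdot J$. Hence $\mathfrak aA=eA$. ∎

**Corollary 6.** *Suppose $\pi_1G$ is torsion-free. On every $W$-stable affine open $U\subseteq Y$ there is $f\in\Gamma(U,\mathcal O(D))$ with $Jf=1$.*

*Proof.* The derived group $G_1$ is simply connected. Let $Y_1$, $Y_0$ and $\overline Y$ be the abelian schemes attached to $T\cap G_1$, to the connected centre, and to $G/G_1$. The map $Y_0\to\overline Y$ is faithfully flat. After base change along it, the $W$-invariant map $Y\to\overline Y$ becomes the projection $Y_0\times_SY_1\to Y_0$, compatibly with $W$ and $D$.

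By Proposition 5 and descent, a suitable $f$ exists over each affine open of $\overline Y$. So it exists locally on $Y/W$. Since $J$ is $\mathcal O_{Y/W}$-linear, a partition of unity on the affine scheme $U/W$ gives $f$ on $U$. ∎

## 3. Equivariant elliptic cohomology

For a compact abelian Lie group $A$, let $\mathsf Y_A$ be the spectral scheme of homomorphisms from $\widehat A$ to the oriented elliptic curve. It is flat over $R$, with underlying scheme $Y_A=\operatorname{Hom}(\widehat A,E)$.

We use the following foundations. For abelian groups they are constructed in [GM, GLP]. The extension to other groups is right induction of global spectra [Sch, §4.5].

**(E1)** There are genuine commutative $R$-algebra $G$-spectra $R_G$, natural in $R$ and compatible with restriction. They are *cofree*: $R_G\simeq F(E\mathcal Ab_+,R_G)$, where $\mathcal Ab$ is the family of abelian subgroups. For abelian $A$ we have $R^A=\Gamma(\mathsf Y_A,\mathcal O)$, compatibly with inclusions and conjugations. The spectrum $\mathrm{TMF}_G$ is the limit of the $R_G$ over the affine étale charts of $\mathcal M_{ell}$.

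**(E2)** For abelian $A$, each virtual representation $V$ determines an invertible sheaf on $\mathsf Y_A$ with global sections $R[V]^A$. This is compatible with sums and restriction.

**(E3)** For a torus $T$ there is an exact, contravariant, symmetric monoidal functor $\mathcal F$ from finite $T$-spectra to $\operatorname{QCoh}(\mathsf Y_T)$, natural in $T$. It satisfies $\Gamma\mathcal F(X)=F(X,R_T)^T$ and $\mathcal F(T/A_+)=\mathcal O_{\mathsf Y_A}$. The sheaf in (E2) is $\mathcal F(S^{-V})$. We put $\mathcal Ell_T^n=\pi_{-n}\mathcal F$.

The cofibre sequence $S(\mathbb C_\lambda)_+\to S^0\to S^{\mathbb C_\lambda}$ shows that $\mathcal F(S^{\mathbb C_\lambda})$ is even. It also shows that the Euler map identifies its $\pi_0$ with the ideal sheaf of $D_\lambda$. Hence $\mathcal F(S^{-V})$ is even, with $\pi_0=\mathbb L_V$.

The normalizer of $T$ preserves the Euler map of the part of $V$ on which $T$ acts nontrivially, and it acts on $S^{V^T}$ with degree $\epsilon_V$. So the Weyl group acts on $\mathbb L_V$ as described in §1. The character map $\chi$ is restriction to $T$, followed by passage to a section of $\mathbb L_V$.

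We also need localizations. For $s\in\pi_0R[V']^G$, let $R_G[s^{-1}]=\operatorname{colim}_jS^{jV'}\wedge R_G$. By (E2), its $A$-fixed points are the functions on the open subscheme $(\mathsf Y_A)_s$ where $s$ does not vanish. In what follows, $(\mathcal R,U)$ denotes either $(R_G,Y)$ or $(R_G[s^{-1}],Y_s)$. For $\mathcal R$, the map $\chi$ takes values in sections over $U$.

**Lemma 7.** *Formula (1) holds for $\mathcal R$, for every compact connected $G$ and every closed $H\supseteq T$.*

*Proof.* Let $\tau$ be the tangent bundle of $G/H$. The transfer is induced by the Pontryagin–Thom map $c:S^0\to(G/H)^{-\tau}$. The $T$-fixed points of $G/H$ are indexed by $W/W_H$. Their inclusion, and its Spanier–Whitehead dual, give $T$-maps
$$\bigvee_wS^{-\tau_w}\xrightarrow{\ i\ }(G/H)^{-\tau}\xrightarrow{\ c'\ }\bigvee_wS^0 .$$
The composite $c'c$ is the diagonal, and $c'i$ is a wedge of Euler maps.

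There are finitely many proper isotropy groups of $T$ on $G/H$, and each lies in the kernel of a nontrivial character. By (E3) and induction over cells, $\mathcal F(c')$ is an equivalence away from finitely many $D_\lambda$. So is $\mathcal F(c'i)$. On this open set,
$$c^*=\mathrm{sum}\circ((c'i)^*)^{-1}\circ i^*.$$

Under our identifications, the Euler maps act as the identity on rational sections. A $G$-equivariant class $x$ has $i^*x=(w\chi(x))_w$. So (1) holds away from finitely many $D_\lambda$, and hence everywhere. ∎

**Lemma 8.** *Suppose $\mathcal R$ is cofree. Let $H\supseteq T$ be connected with $\pi_1H$ torsion-free. If $u\in\pi_0\mathcal R^H$ satisfies $\chi(u)=1$, then $u$ is a unit.*

*Proof.* By cofreeness, it suffices to show that $u$ restricts to a unit on each closed abelian $A\subseteq H$. Equivalently, $u$ must not vanish at any geometric point $y$ of $Y_A$, respectively of $(Y_A)_s$.

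Such a point is a homomorphism $\widehat A\to E(k)$. Its image is $\widehat B$ for a closed subgroup $B\subseteq A$, and $y\in Y_B$. Finite subgroups of $E(k)$ are generated by two elements. Hence $B$ is topologically generated by two commuting elements $a$ and $b$.

Since $\pi_1H$ is torsion-free, the centralizer of $a$ in $H$ is connected [Bo]. A maximal torus of this centralizer that contains $b$ also contains $a$. So $B$ is $H$-conjugate into $T$. The value of $u$ at $y$ is therefore a value of $\chi(u)$, namely $1$. ∎

## 4. Proofs of Theorems 1–3

### Proof of Theorem 1

Since $\mathcal O(D)$ has no higher cohomology,
$$\pi_0R[\mathfrak g/\mathfrak t]^T=H^0(Y,\mathcal O(D)).$$
By Lemma 7, $\chi\circ\pi_!=J$. Part (a) is now Proposition 5.

Let $G$ be simply connected, and choose $f$ with $Jf=1$. By Lemma 8, $u=\pi_!f$ is a unit. Replace $f$ by $u^{-1}f$. The projection formula gives $\pi_!f=1$, and more generally
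$$\pi_!(f\cdot\operatorname{res}_Tx)=x.\tag{2}$$
This proves (b) for $H=T$. For general $H$, use the transfer of $f$ from $T$ to $H$ in place of $f$. ∎

### The sheaves on $Y/W$

Let $G$ be simply connected and fix $f$ as above. The projection formula also shows that every $R_G$-module $N$ is naturally a retract of $F(G/T_+,N)$. In particular, every $R_G[s^{-1}]$ is cofree.

**Lemma 9.** *If $H^i(U,\mathbb L_V(D))=0$ for $i>0$, then $\mathcal R[V]^G$ is even and $\chi:\pi_0\mathcal R[V]^G\to\Gamma(U,\mathbb L_V)^W$ is bijective.*

*Proof.* By (2), $\mathcal R[V]^G$ is a retract of $\mathcal R[V+\mathfrak g/\mathfrak t]^T$. The latter is even, with $\pi_0=\Gamma(U,\mathbb L_V(D))$. The inclusion is $x\mapsto f\chi(x)$, so $\chi$ is injective. If $t$ is an invariant section, then $\chi(\pi_!(ft))=J(f)\,t=t$. ∎

Take $V_1=\mathfrak g_{\mathbb C}-\mathbb R^{2r}$, so that $\mathbb L_{V_1}=\mathcal O(2D)$. By Lemma 9,
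$$\bigoplus_{j\ge0}\pi_0R[jV_1]^G\cong\bigoplus_{j\ge0}H^0(Y,\mathcal O(2jD))^W .$$
The Proj of this graded ring is $Y/W$. For a finite $G$-spectrum $X$, let $\mathcal Ell_G^n(X)$ be the sheaf associated with the graded module $\bigoplus_jR_G^{n+jV_1}(X)$.

If $s$ is homogeneous of positive degree, then $Y_s$ is affine. The sections of $\mathcal Ell_G^n(X)$ over $Y_s/W$ are $R_G[s^{-1}]^n(X)$. When $X$ is a $G$-space, cofreeness shows that this is the cohomology of the open part $s\neq0$ of Gepner and Meier's $\mathrm{Ell}(X/\!/G)$.

Cover $Y$ by finitely many $Y_s$. The resulting Čech cube of localizations is a limit diagram for the $T$-theory. By the natural retraction, it is one for the $G$-theory too. This gives a spectral sequence
$$H^i(Y/W,\mathcal Ell_G^n(X))\Longrightarrow R_G^{n+i}(X).\tag{3}$$

### Proof of Theorem 2

Part (a) is Lemma 9 for the affine opens $Y_s$. Part (b) is Lemma 9 for $U=Y$ and $V=0$, followed by passage to the limit for $\mathrm{TMF}$.

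For (c), put $\mathcal N=(\rho_*\mathbb L_V)^W$. By Lemma 7, $J$ maps $\rho_*\mathbb L_V(D)$ into $\mathcal N$. The composite
$$\mathcal N\hookrightarrow\rho_*\mathbb L_V\xrightarrow{\ f\ }\rho_*\mathbb L_V(D)\xrightarrow{\ J\ }\mathcal N\tag{4}$$
is the identity. So $\mathcal N$ is a direct summand of both middle terms.

We have $\sum_{\alpha>0}\alpha(x)^2=hI(x,x)$. If $k>-h$, then $\mathbb L_V(D)$ is ample, and its cohomology is projective and concentrated in degree $0$. If $k<0$, then $\mathbb L_V$ is anti-ample, and its cohomology is projective and concentrated in degree $r\geq1$. The same conclusions hold for the summand $\mathcal N$. In particular, $\mathcal N$ has no cohomology when $-h<k<0$. Together with (3) and Lemma 9, this proves everything except the ranks.

The identity (4) persists under base change, so the formation of $\mathcal N$ and of its cohomology commutes with base change. The rank at a point of $S$ therefore depends only on the geometric fibre of $E$. It is locally constant on the étale charts of the connected stack $\mathcal M_{ell}$. So we may compute it over $\mathbb C$.

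Let $\sigma$ be the odd theta function of [Ga, §7], and put $\sigma_V=\prod\sigma(z^\lambda)^{m_\lambda}$. Since $G$ is simply connected, $V$ is spin, and $\sigma_V$ is a meromorphic theta function of level $k$. Since $\det V$ is trivial, $w\sigma_V=\epsilon_V(w)\sigma_V$. As in [Ga], multiplication by $\sigma_V$ is an equivariant isomorphism $\mathbb L_V\cong\Theta^k$.

For $j\geq0$, the invariant theta functions of level $j$ and the anti-invariant theta functions of level $j+h$ both form spaces of dimension $N_j$ [Lo; Ka, Ch. 13]. This gives the rank for $k\ge0$. For $k\le-h$, apply Serre duality, noting that $W$ acts on the translation-invariant top form of $Y$ by $\det$. ∎

### Proof of Theorem 3

By the Serre–Tate theorem, the formal group of $\mathbf E$ is that of the universal deformation $E$ of a supersingular curve. So $\mathbf E^0(BT)$ is the completion $\widehat{\mathcal O}$ of $\mathcal O_Y$ along the zero section. The Thom isomorphism gives $\mathbf E^0(BT^{-\mathfrak g/\mathfrak t})=\widehat{\mathcal O}(D)$.

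The Borel-equivariant transfer satisfies $\operatorname{res}\circ\pi_!=J$. This follows from the proof of Lemma 7, with Euler classes inverted in place of removing divisors; see also [BE].

Corollary 6 supplies $f\in\widehat{\mathcal O}(D)$ with $Jf=1$. Then $\pi_!f$ has augmentation $1$. Since $BG$ is connected, $\pi_!f$ is a unit in $\mathbf E^0(BG)$. As in (2), restriction $N^*(BG)\to N^*(BT)$ is therefore injective for every $\mathbf E$-module $N$.

Take $N=\mathbf E$ or $N=\mathbf E/(p,u_1)$. In the second case, the cohomology of $BT$ and of its Thom spectrum is obtained by reduction modulo $(p,u_1)$. The Euler classes of the roots remain nonzero in the domain $\widehat{\mathcal O}/(p,u_1)$, so the formula $\operatorname{res}\circ\pi_!=J$ still holds.

In both cases, an invariant class $t$ satisfies $t=\operatorname{res}\pi_!(ft)$. Thus $N^*(BG)\cong N^*(BT)^W$. Finally, $K(2)$ is a retract of $\mathbf E/(p,u_1)$, and a retract of an isomorphism is an isomorphism. ∎

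## 5. Flag varieties

Assume the hypotheses of Theorem 4. We use the following result. Over $\mathbb C$ it is due to Looijenga [Lo] and Bernstein–Schwarzman. Over a regular base it is due to Davis [Da, §§3–4], building on work of Friedman and Morgan.

> There is an ample $W$-linearized line bundle $\Theta$ on $Y$ such that each $s_\alpha$ acts trivially on $\Theta|_{D_\alpha}$, and $\operatorname{Spec}\bigoplus_{j\ge0}H^0(Y,\Theta^j)^W$ is an affine space bundle over $S$. The weights of $\mathbb G_m$ on its fibres are the comarks $g_0,\dots,g_r$ of the affine Dynkin diagram.

The scheme $\widetilde Y/W$ is the complement of the vertex section, so it is regular. The map $\widetilde Y\to\widetilde Y/W$ is a finite surjection of regular integral schemes, and is therefore flat. Hence $Y\to\mathcal P_G$ is finite and faithfully flat of degree $|W|$.

Let $\mathcal B_H$ be the direct image on $Y$ of the structure sheaf of $Y\times_{\mathcal P_G}\mathcal P_H$. Then $\mathcal B_T$ is locally free. By flatness, $\mathcal B_H=\mathcal B_T^{W_H}$, with $W_H$ acting on the second factor. Put $\mathcal A_H=\mathcal Ell_T^0(G/H)$.

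### Proof of Theorem 4(a) for $H=T$

We show that $\mathcal A_T$ and $\mathcal B_T$ both equal the moment graph sheaf
$$\mathcal G=\Big\{(a_w)\in\prod_W\mathcal O_Y\ :\ a_w-a_{s_\alpha w}\in\mathcal O(-D_\alpha)\text{ for all }w,\alpha\Big\}.$$
Over $\mathbb C$, this is Ganter's $\mathcal Ell_T(G/T)$.

The Bruhat cells filter $\mathcal F(G/T_+)$. The graded pieces are even, with $\pi_0$ equal to
$$\mathcal O\Big(-\sum_{\alpha>0,\ w^{-1}\alpha<0}D_\alpha\Big).$$
So the odd cohomology vanishes and $\mathcal A_T$ is locally free. Restriction to the fixed points embeds $\mathcal A_T$ in $\prod_W\mathcal O_Y$, inducing the inclusions of these ideal sheaves on graded pieces. Restricting to the invariant two-spheres shows that $\mathcal A_T\subseteq\mathcal G$.

The sections $y\mapsto(y,w^{-1}y)$ of $\widetilde Y\times_{\widetilde Y/W}\widetilde Y$ define a map $\mathcal B_T\to\prod_W\mathcal O_Y$. It is generically an isomorphism, hence injective. Its image lies in $\mathcal G$, because $s_\alpha$ fixes the preimage of $D_\alpha$ in $\widetilde Y$.

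Since $Y$ is regular, a locally free sheaf is the intersection of its stalks in codimension one. So it suffices to prove that both inclusions in $\mathcal G$ are equalities at each point $\eta$ of codimension one.

By the Smith normal form, $Y^w=\ker(w-1)$ is flat over $S$, of fibre codimension $\operatorname{rank}(w-1)$. If $w\neq1$ and $\eta\in Y^w$, then $w$ must be a reflection and $\eta$ must lie over the generic point of $S$, which has characteristic zero. Moreover $Y^{s_\alpha}=D_\alpha$, since the coroots are primitive.

If $\eta\notin D$, the inertia group is trivial, and all three stalks equal $\prod_W\mathcal O_\eta$.

Now let $\eta\in D_\alpha$. It lies on no other root divisor, and $D_\alpha$ is reduced at $\eta$. The stalk $\mathcal G_\eta$ has colength $|W|/2$ in $\prod_W\mathcal O_\eta$. The stalk $\mathcal A_{T,\eta}$ has the same colength, since $w^{-1}\alpha<0$ for exactly half of the elements $w$. So these two stalks agree.

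At the generic point of the fibre of $\widetilde Y$ over $\eta$, the inertia group is $\{1,s_\alpha\}$. Let $O$ be the strict henselization of $\widetilde Y/W$ at the image of this point. Over $O$, the cover is induced from a quadratic extension $O'=O[t]$, where $t$ is a uniformizer and $s_\alpha t=-t$. The image of $O'\otimes_OO'$ in $O'\times O'$ is $\{(a,b):a\equiv b\bmod t\}$. Thus $\mathcal B_{T,\eta}=\mathcal G_\eta$ as well.

### Proof of Theorem 4(a) for general $H$

Let $\mathcal R=R_G[s^{-1}]$ with $Y_s$ affine. Apply Corollary 6 and Lemmas 7 and 8 to $H$. They show that $1\in\pi_0\mathcal R^H$ is a transfer from $T$. Hence restriction $\mathcal R_H^*(G/T)\to\mathcal R_T^*(G/T)$ has a retraction that is linear over its source.

This restriction is the pullback
$$\mathcal R_G^*(G/T\times G/H)\to\mathcal R_G^*(G/T\times G/T).$$
Using the first factor to pass to $T$, it is the map $\mathcal Ell_T^*(G/H)\to\mathcal Ell_T^*(G/T)$ on sections over $Y_s$. So $\mathcal Ell_T^{\rm odd}(G/H)=0$, and $\mathcal A_H$ is locally a direct summand of $\mathcal A_T$.

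We have $\mathcal A_H\subseteq\mathcal A_T^{W_H}$, and both sheaves have generic rank $|W/W_H|$ by localization. Their quotient is a torsion subsheaf of the locally free sheaf $\mathcal A_T/\mathcal A_H$, so it vanishes. Therefore
$$\mathcal A_H=\mathcal A_T^{W_H}=\mathcal B_T^{W_H}=\mathcal B_H .$$

### Proof of Theorem 4(b)

Under (a), $\varphi$ is the natural map $Y\times_{\mathcal P_G}Y\to Y\times_{Y/W}Y$. If all $g_i=1$, then $\mathcal P_G=Y/W$, and $\varphi$ is an isomorphism.

If some $g_i>1$, choose a geometric point $y$ of characteristic zero lying over the $i$-th coordinate point of $\mathcal P_G$. The fibre of $\varphi$ over $(y,y)$ is the stabilizer $\mu_{g_i}$. So $\varphi$ is not injective.

All comarks equal $1$ precisely in types $A$ and $C$.

### Proof of Theorem 4(c)

Work with $\mathcal R=R_G[s^{-1}]$ and $Y_s$ affine. By (E3) and the local freeness of $\mathcal A_T$, either projection $p_1,p_2:(G/T)^2\to G/T$ gives a Künneth isomorphism
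$$\mathcal R_G^n\big((G/T)^2_+\wedge X\big)\cong\mathcal R_G^0\big((G/T)^2\big)\otimes_{\mathcal R_G^0(G/T)}\mathcal R_G^n(G/T_+\wedge X).$$
Thus the simplicial $G$-space $(G/T)^{\bullet+1}$ defines a finite flat groupoid over $Y_s$. The module $\mathcal R_T^n(X)$ carries a descent datum for this groupoid.

By (a), the groupoid is the restriction of $Y\times_{\mathcal P_G}Y\rightrightarrows Y$ to $Y_s$. The structure maps agree because both groupoids are flat and restrict to the action groupoid of $W$ on a dense open set. Faithfully flat descent now gives the required coherent sheaf on $\mathcal P_G$.

The sections of its direct image over $Y_s/W$ are the classes $x\in\mathcal R_T^n(X)$ with $p_1^*x=p_2^*x$. Restriction maps $\mathcal R_G^n(X)$ injectively into this set. Conversely, if $p_1^*x=p_2^*x$, then the projection formula and base change give
$$x=p_{1!}(p_2^*f\cdot p_1^*x)=p_{1!}\,p_2^*(fx)=\operatorname{res}\pi_!(fx).$$
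So the direct image is $\mathcal Ell_G^n(X)$. ∎

**Remark.** The hypothesis on $\pi_1H$ cannot be dropped, even over $\mathbb C$. Take $H=SO(4)\subset G=G_2$. The diagonal subgroup $(\mathbb Z/2)^2\subset SO(3)\subset H$ lies in no torus of $H$, but it is $G$-conjugate to $T[2]$. The conjugacy class of the map $T[2]\to H$ attached to a point of $(G/H)^{T[2]}$ is locally constant. So this fixed set has components without $T$-fixed points. They contribute a nonzero $W$-invariant torsion idempotent to Grojnowski's sheaf $\mathcal Ell_T(G/H)$. A hypothesis on $H$ is therefore also needed for the isomorphism $(G/H)_{A_G}\cong A_H$ in [Ga, Theorem 4.6].
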